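\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\E}{\mathcal E}
\newcommand{\B}{\mathcal B}
\newcommand{\LL}{\mathcal L}
\newcommand{\NN}{\mathcal N}
\newcommand{\RR}{\mathcal R}
\newcommand{\supp}{\operatorname{supp}}

\title[Super-exponential growth for 2D Euler]{Super-exponential growth for the incompressible Euler equation in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Smooth solutions of the 2D Euler equation grow at most double exponentially in time. This rate is attained at a solid boundary, whereas the examples known without boundary give at best exponential growth. We prove that super-exponential growth occurs on $\R^2$, and that it is generic. Let $1<\gamma<8/7$. For a residual set of initial velocities in $H^\infty$, the $C^3$ norm of the vorticity exceeds $\exp(t^\gamma)$ along a sequence of times tending to infinity, and the velocity gradient is unbounded. For a residual set of $C^1$ vorticities, the vorticity gradient grows at the same rate. The proof follows the principle of Bourgain and Li that large Lagrangian deformation induces norm inflation. The deformation is produced by slowly stripping a vortex dipole.
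\end{abstract}
\maketitle

\section{Introduction}
The vorticity $\omega$ and the velocity $u$ of an ideal fluid filling the plane satisfy
\begin{align}\label{euler}
\begin{cases}
\partial_t\omega+u\cdot\nabla\omega=0,\qquad (t,x)\in[0,\infty)\times\R^2,\\
u=J\nabla(-\Delta)^{-1}\omega,\\
\omega\big|_{t=0}=\omega_0,
\end{cases}
\end{align}
where $J\nabla=(\partial_2,-\partial_1)$. We write $X(t,x)$ for the flow of $u$. Regular data give global regular solutions \cite{W,Y63,MB}. The proof shows that $\|\nabla u(t)\|_\infty$ grows at most exponentially, and that $DX(t)$ and the derivatives of $\omega(t)$ grow at most double exponentially.

Lower bounds have a long history, for which we refer to Yudovich \cite{Y00} and to the survey \cite{DE}. Kiselev and \v Sver\'ak \cite{KS} proved that the double exponential rate is attained in the disk, and Zlato\v s \cite{Z25} did so in the half-plane. Both examples rely on vorticity which does not vanish on the boundary.

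Much less is known when there is no boundary. On the torus, Denisov obtained superlinear growth of $\nabla\omega$ \cite{D09}, and double exponential amplification on any finite time interval for data whose gradient is already very large \cite{D15}. Zlato\v s \cite{Z15} obtained exponential growth of $\nabla\omega$ for $C^{1,\alpha}$ data, and of $\nabla^2\omega$ for smooth data. On the plane, Choi and Jeong \cite{CJ} proved linear growth of $\nabla\omega$ near the Lamb dipole, and Jeong, Yao and Zhou \cite{JYZ} proved superlinear growth. Recently Alazard and Said \cite{AS} showed that unbounded growth is generic in the sense of Baire, on both the torus and the plane. All these lower bounds are compatible with a velocity gradient that stays bounded. To our knowledge the following question has remained open.

\begin{prob}\label{prob}
In the absence of a boundary, can a regular solution of the 2D Euler equation grow faster than every exponential? Can $\|\nabla u(t)\|_\infty$ be unbounded?
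\end{prob}

We answer both questions. Informally, the result is this.

\medskip\noindent\textbf{Theorem.} On $\R^2$, the generic regular solution grows super-exponentially and has unbounded velocity gradient.
\medskip

The first precise statement concerns smooth data. Let $\mathcal X$ be the Fr\'echet space of divergence-free vector fields in $H^\infty(\R^2)=\bigcap_kH^k(\R^2)$.

\begin{thm}[Smooth case]\label{thm1}
There is a dense $G_\delta$ set of initial velocities $u_0\in\mathcal X$ with the following property. For every $1<\gamma<8/7$ there are times $t_n\to\infty$ at which
\begin{enumerate}
\item $\|\nabla^3\omega(t_n)\|_\infty>\exp(t_n^\gamma)$;
\item $\|\nabla u(t_n)\|_\infty>t_n^{\gamma-1}$;
\item $\|\nabla\omega(t_n)\|_\infty>\exp(t_n^{\gamma/2})$.
\end{enumerate}
\end{thm}

The second statement concerns the vorticity gradient in its own natural class. Let $\mathcal Y$ be the completion of $C_c^\infty(\R^2)$ in the norm $\|f\|_{L^1}+\|f\|_{C^1}$.

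\begin{thm}[$C^1$ case]\label{thm2}
There is a dense $G_\delta$ set of initial vorticities $\omega_0\in\mathcal Y$ with the following property. For every $1<\gamma<8/7$ there are times $t_n\to\infty$ at which
\begin{align*}
\|\nabla\omega(t_n)\|_\infty>\exp(t_n^\gamma).
\end{align*}
\end{thm}

Both theorems follow from a result on small compactly supported vorticities.

\begin{thm}[Local construction]\label{thm3}
Let $1<\gamma<8/7$, $k\in\mathbb N$ and $\epsilon>0$. There exist $\omega_0\in C_c^\infty(\R^2)$ with $\|u_0\|_{H^k}+\|\omega_0\|_{\mathcal Y}<\epsilon$, and a time $t>1/\epsilon$, such that
\begin{align}\label{four}
\begin{aligned}
\|DX(t)\|_\infty&>\exp(t^\gamma),&\qquad \|\nabla^3\omega(t)\|_\infty&>\exp(t^\gamma),\\
\|\nabla u(t)\|_\infty&>t^{\gamma-1},& \|\nabla\omega(t)\|_\infty&>\exp(t^{\gamma/2}).
\end{aligned}
\end{align}
\end{thm}

\begin{rem}
We do not reach the double exponential rate, and we do not expect $8/7$ to be optimal. Theorems \ref{thm1} and \ref{thm2} give growth along a sequence of times, and they do not provide compactly supported data. For smooth data the super-exponential bound is proved for $\nabla^3\omega$, while the bound for $\nabla\omega$ is the stretched exponential in Theorem \ref{thm1}(3).
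\end{rem}

The plan of the proof comes from the work of Bourgain and Li \cite{BL} on ill-posedness in borderline Sobolev spaces. They let weak vorticity on many dyadic scales create a large Lagrangian deformation, convert the deformation into norm inflation by a small perturbation, and glue distant copies. In their problem the many scales can be placed in the datum. Here the datum has to be small in every Sobolev space, so the flow must generate the scales itself. This is the main new point. The argument has three steps.

\begin{itemize}
\item[Step 1.] Stripping of a dipole. The vorticity is odd in $x_2$. A concentrated dipole carries an oval of fluid, and we fill the upper half of the oval with a smooth plateau of weak vorticity $\delta$. A second dipole runs ahead at distance $\sim\sqrt t$ and makes the oval shrink at the rate $t^{-3/2}$. The edge of the plateau is peeled off and left behind. The rear stagnation point therefore receives only plateau fluid, which it presses against the axis. At time $t$ the vorticity equals $\delta$ at height $e^{-ct}$. Down to that scale the axis behaves like a wall carrying vorticity.

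\item[Step 2.] Large Lagrangian deformation. At the front stagnation point the plateau now fills a sector over $\sim t$ dyadic scales. The strain there is $\gtrsim\delta t$, and a segment of the axis is compressed by the factor $\exp(-c\delta t^2)$.

\item[Step 3.] Inflation and gluing. A small perturbation turns the compression into growth of derivatives. To follow the solution up to time $T$ we use vortex cores of radius $a\approx T^{-3/8}$. Normalizing the datum then changes the time to $Ta^{-2}\approx T^{7/4}$, which explains the exponent $8/7$. Finally the solution is placed far from an arbitrary given one.
\end{itemize}

Several other ingredients are borrowed. That stripping creates steep vorticity gradients is well known in the physics literature \cite{LD}, and the motion of two coaxial pairs of point vortices goes back to Love \cite{Lo}. The logarithmic strain of a sector is the mechanism of Bahouri and Chemin \cite{BC}. Lemma \ref{strain} is a variant of the key lemma of \cite{KS}, and Step 2 is modeled on that paper. The control of the cores follows Meyer \cite{M}, who combined the stability estimate of Yan and Yao \cite{YY} with the confinement method of Iftimie, Sideris and Gamblin \cite{ISG}. Baire's theorem was used for growth questions in \cite{DE,AS}.

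Section 2 collects preliminary facts. Steps 1 and 2 occupy Sections 3 and 4, and Step 3 is carried out in Sections 5 and 6.

\section{Notation and preliminaries}
We write $A\lesssim B$ or $A=O(B)$ if $|A|\le CB$, and $A\sim B$ if $A\lesssim B\lesssim A$. We use the standard theory of \eqref{euler}, see \cite{MB}. On a bounded time interval the Sobolev norms of a smooth solution are controlled by those of its datum. The solution map is continuous on $\mathcal X$. Solutions with vorticity in $L^1\cap L^\infty$ are unique, and they converge weakly when their data converge in $L^1\cap L^\infty$.

Let $\HH=\{x_2>0\}$ and $\bar y=(y_1,-y_2)$. A function on $\HH$ is identified with its odd extension. For odd vorticity $f$ the velocity is $J\nabla Gf$, where
\begin{align*}
Gf(x)=\int_\HH G(x,y)f(y)\,dy,\qquad G(x,y)=\frac1{2\pi}\log\frac{|x-\bar y|}{|x-y|}.
\end{align*}
We have $\partial_{x_1}G=-\partial_{y_1}G$ and
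\begin{align}\label{kernel}
0\le G(x,y)\le\frac{x_2}{\pi|x-y|},\qquad|\nabla_yG(x,y)|=\frac{x_2}{\pi|x-y||x-\bar y|}.
\end{align}

\begin{lem}[Strain at the axis]\label{strain}
Let $\|f\|_1+\|f\|_\infty\lesssim1$ and $u=J\nabla Gf$. For $b\in\R$ and $r>0$ put
\begin{align*}
S_f(b,r)=\frac2\pi\int_{\HH\cap\{|y-(b,0)|>r\}}\frac{(b-y_1)y_2}{|y-(b,0)|^4}f(y)\,dy.
\end{align*}
Then, with $r=|x-(b,0)|$,
\begin{align}\label{s1}
u(x)-u(b,0)=S_f(b,r)\,(b-x_1,\,x_2)+O(r).
\end{align}
Moreover $|S_f(b,r)|\lesssim\log(2+1/r)$, and
\begin{align}\label{s2}
|S_f(b,r)-S_f(b',r')|\lesssim1+\log(r/r')\qquad\text{if }r'\le r\text{ and }|b-b'|\le r.
\end{align}
\end{lem}

\begin{proof}[Proof of Lemma \ref{strain}]
Take $b=0$. The region $|y|\le2r$ contributes $O(r)$ to each term of \eqref{s1}. For $|y|>2r$, the second order Taylor polynomial of $G(\cdot,y)$ at the origin is
\begin{align*}
\frac{x_2y_2}{\pi|y|^2}+\frac{2x_1x_2y_1y_2}{\pi|y|^4}.
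\end{align*}
The gradient of the remainder is $O(r^2|y|^{-3})$, which integrates to $O(r)$. This gives \eqref{s1}. The other two bounds hold because the kernel of $S_f$ is smooth away from $(b,0)$ and homogeneous of degree $-2$.
\end{proof}

Fix a radial nonincreasing probability density $\rho_*\in C_c^\infty(B(0,1))$, and let $\rho_a=a^{-2}\rho_*(\cdot/a)$. For a compactly supported rearrangement $\rho$ of $\rho_a$ define the energy defect
\begin{align*}
\E(\rho)=\iint\log|y-y'|\,\bigl(\rho(y)\rho(y')-\rho_a(y)\rho_a(y')\bigr)\,dy\,dy'.
\end{align*}
The $L^1$ stability theorem of Yan and Yao \cite[Theorem 1.1]{YY}, for the logarithmic kernel, states that
\begin{align}\label{yy}
\min_{z\in\R^2}\|\rho-\rho_a(\cdot-z)\|_1^2\le C(\rho_*)\,\E(\rho).
\end{align}
Both sides are invariant under dilation, so the constant does not depend on $a$. We need the following consequences (compare \cite{M}).

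\begin{lem}[Almost radial cores]\label{core}
Let $a$ be small and $5a\le R\le1$. Suppose that $\supp\rho\subset\overline{B(0,R)}$, $\int y\rho=0$ and $\E=\E(\rho)\le a^2$.
\begin{enumerate}
\item The mass of $\rho$ outside $B(0,5a)$ is $O(\E)$.
\item If $|f(y)|\le|y|^2$ on $B(0,R)$ and $|\nabla f(y)|\le|y|$ on $B(0,2a)$, then
$|\int f(\rho-\rho_a)|\lesssim a^2\sqrt\E+R^2\E$.
\item Fix $r>0$. If $f$ is harmonic and $|f|\le1$ on $B(0,2r)$, then
$|\int_{B(0,r)}f\rho-f(0)|\le C_r(a^2\sqrt\E+\E)$.
\end{enumerate}
\end{lem}

\begin{proof}[Proof of Lemma \ref{core}]
Write
\begin{align*}
\E=\int_0^\infty\Bigl(\iint_{|y-y'|>s}\bigl(\rho(y)\rho(y')-\rho_a(y)\rho_a(y')\bigr)dy\,dy'\Bigr)\frac{ds}s.
\end{align*}
The inner integral is nonnegative by the Riesz rearrangement inequality, and its second term vanishes for $s\ge2a$. Hence $\iint_{|y-y'|>3a}\rho(y)\rho(y')\lesssim\E$. Let $z$ be a minimizer in \eqref{yy}. At least half of the mass of $\rho$ lies in $B(z,a)$, so the mass outside $B(z,4a)$ is $O(\E)$. Therefore
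\begin{align*}
|z|=\Bigl|\int(y-z)\bigl(\rho-\rho_a(\cdot-z)\bigr)\Bigr|\lesssim a\sqrt\E+R\E.
\end{align*}
In particular $|z|\le a$, and (1) follows. For (2), combine
\begin{align*}
\int f\bigl(\rho-\rho_a(\cdot-z)\bigr)=O(a^2\sqrt\E+R^2\E),\qquad\int f\bigl(\rho_a(\cdot-z)-\rho_a\bigr)=O(a|z|).
\end{align*}
For affine $f$, (3) follows from (1) and $\int y\rho=0$. If $f(0)=0$ and $\nabla f(0)=0$, then $\int f\rho_a=0$ by the mean value property, and we apply (2) to a multiple of $f1_{B(0,r)}$.
\end{proof}

Next we describe the model flow. Let $\psi_c=4\pi G(\cdot,c)$. A point vortex of circulation $4\pi$ at height $h$ travels, together with its mirror image, at speed $1/h$. For $h=1$ the stream function in the moving frame is
\begin{align*}
\Psi_0=\psi_{(0,1)}-x_2=:x_2\phi_0.
\end{align*}
The function $\phi_0$ is smooth up to the axis, where it equals the horizontal velocity
\begin{align*}
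U(x_1)=\frac{3-x_1^2}{1+x_1^2}.
\end{align*}
The stagnation points are $P=(-\sqrt3,0)$ and $Q=(\sqrt3,0)$.

\begin{lem}[The oval]\label{oval}
The set $\Gamma=\{\phi_0=0\}$ is a smooth arc joining $Q$ to $P$ and meeting the axis orthogonally. The function $\phi_0$ is positive under $\Gamma$ and negative outside. On $\Gamma$,
\begin{align*}
|x|^2\ge3,\qquad x_1^2\le3-\tfrac23x_2^2,\qquad x\cdot\nabla\phi_0<0.
\end{align*}
\end{lem}

\begin{proof}[Proof of Lemma \ref{oval}]
Let $f=2x_2\coth(x_2/2)-1-|x|^2$, which is even in $x_2$. A computation gives $e^{\Psi_0}-1=(1-e^{-x_2})|x-(0,1)|^{-2}f$. Thus $\phi_0$ is a positive smooth multiple of $f$ away from $(0,1)$. The first two inequalities follow from $4\le2x_2\coth(x_2/2)\le4+x_2^2/3$. On $\{f=0\}$ we have $x\cdot\nabla f\le1-|x|^2<0$. Hence every ray from the origin crosses this set exactly once, transversally.
\end{proof}

Note that $\partial_1\phi_0(P)=-\partial_1\phi_0(Q)=\sqrt3/2$ and $\partial_2^3\Psi_0(Q)=-U''(\sqrt3)=-1$. We fix a small $r_1\in(0,1/10)$ such that
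\begin{align}\label{r1}
\partial_1\phi_0\ge\tfrac23\ \text{ on }B(P,3r_1),\qquad\partial_1\phi_0\le-\tfrac23\ \text{ and }\ \partial_2^3\Psi_0\le-\tfrac12\ \text{ on }B(Q,3r_1).
\end{align}

\section{Local construction: stripping of a dipole}
The construction depends on a large parameter $T$. Put
\begin{align*}
\ell=\log T,\qquad t_0=\ell^{10},\qquad\delta=\ell^{-20},\qquad a=\ell^{-5}T^{-3/8},\qquad\eta=\eta(t)=t^{-3/2}.
\end{align*}
We work on the time interval $[t_0,T]$, on which
\begin{align}\label{par}
\ell a^4\le\ell^{-19}\eta,\qquad\eta\le\ell^{-15},\qquad\int_{t_0}^T\eta\,dt\le2\ell^{-5}.
\end{align}
The symbol $o(1)$ refers to $T\to\infty$ and is uniform in all other variables.

Fix a smooth nondecreasing $\chi$ with $\chi=0$ on $(-\infty,1/2]$ and $\chi=1$ on $[1,\infty)$. Fix also a function $\beta_0\in C_c^\infty(\R^2)$ which is odd in $x_2$; it will be specified in Section 5. Let $D_0=\sqrt{8t_0}$. For $\zeta\in[3,5]$ we solve the Euler equation with the odd datum given on $\HH$ by
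\begin{align}\label{data}
\omega(t_0)=4\pi\rho_a\bigl(\cdot-(0,1)\bigr)+4\pi\rho_a\Bigl(\cdot-\bigl(D_0,\tfrac{D_0}{D_0+\zeta}\bigr)\Bigr)+\delta\chi\Bigl(\frac{\Psi_0}{\eta(t_0)}\Bigr)+T^{-10}\beta_0.
\end{align}
This datum belongs to $C_c^\infty(\R^2)$. Transporting each term by the flow, we write
\begin{align*}
\omega=4\pi\rho_1+4\pi\rho_2+\delta\theta+T^{-10}\beta.
\end{align*}
We call $\rho_1,\rho_2$ the \emph{cores} and $\theta$ the \emph{plateau}. On $\HH$ we have $0\le\theta\le1$ and $\|\theta\|_1\lesssim1$. Let $\NN(t)$ be the closure of $\{x\in\HH:\theta(t,x)<1\}$. This set is transported by the flow.

Let $\xi(t)$ be the abscissa of the center of mass of $\rho_1$. \emph{In this section and the next we use the coordinate $x_1-\xi(t)$ in place of $x_1$.} The velocity becomes $v=u-\dot\xi e_1$, and the centers of mass of the cores become $c_1=(0,h_1)$ and $c_2=(D,h_2)$.

Let $g$ be the convolution of $G\theta$ with a radial mollifier at scale $T^{-10}$. Since $\nabla G\theta$ is bounded and log-Lipschitz,
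\begin{align*}
\|\nabla g\|_\infty\lesssim1,\qquad\|\nabla g-\nabla G\theta\|_\infty\lesssim T^{-9},\qquad\|\nabla^2g\|_\infty\lesssim\ell.
\end{align*}
With $\{i,j\}=\{1,2\}$, define
\begin{gather*}
V_i=\frac1{h_i}+\partial_2(\psi_{c_j}+\delta g)(c_i),\qquad Z=D\,(V_2-V_1),\\
\Psi=\psi_{c_1}+\psi_{c_2}+\delta g-V_1x_2.
\end{gather*}
Equivalently,
\begin{align}\label{Psi}
\Psi(t,x)=\Psi_0(x/h_1)+\bigl[\psi_{c_2}(x)-x_2\partial_2\psi_{c_2}(c_1)\bigr]+\delta\bigl[g(x)-x_2\partial_2g(c_1)\bigr].
\end{align}

Let $\B=[-5,5]\times[0,5]$, and let $r_0\le1/100$ be a constant to be fixed in Lemma \ref{cores}. We shall propagate the following conditions.
\begin{itemize}
\item[(B0)] $2\le Z\le6$.
\item[(B1)] $|h_i-1|\le1/\ell$ and $\sqrt{2t}\le D\le\sqrt{14t}$.
\item[(B2)] $|x-c_i|\le r_0$ on $\supp\rho_i$, and $\E(\rho_i)\le\ell a^4$.
\item[(B3)] $\Psi\le\ell^2\eta$ on $\NN\cap\B$. Every point of $\supp\theta$ with $x_1\ge-5$ lies in $\B$ and satisfies $\Psi\ge-\ell^2\eta$ and $x_1\le\sqrt3+r_1/2$.
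\end{itemize}
At time $t_0$ we have $Z=\zeta+o(1)$, and $\Psi=\Psi_0+O(\eta)$ on $\B$ because $\delta\le\eta(t_0)$. So all the inequalities are strict at $t_0$.

\begin{prop}[Stripping]\label{strip}
For large $T$ there is $\zeta\in[3,5]$ such that \textup{(B0)--(B3)} hold on $[t_0,T]$, and
\begin{align}\label{roof}
\NN(t)\cap\bigl\{-4\le x_1\le\sqrt3-r_1,\ x_2=T^{-3}\bigr\}=\varnothing\qquad\text{for }2t_0\le t\le T.
\end{align}
\end{prop}

Until the proof of this proposition we assume that (B0)--(B3) hold on some interval $[t_0,t_*]$, and all statements refer to that interval. We begin with some direct consequences.

By (B1), $D^{-3}\sim\eta$. By (B3), $\theta=1$ on $B(c_1,1/5)$ and $\theta=0$ on $B(c_2,1/5)$. Hence $\nabla G\theta$ is harmonic in these disks and equals $\nabla g$ on $B(c_i,1/10)$. Lemma \ref{core}(3) allows us to replace $\rho_i$ by a Dirac mass, with an error $O(\ell a^4)$, when it is tested against a bounded harmonic function. The self-induced velocity of a core does not move its center of mass. Therefore
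\begin{gather}
\dot\xi=V_1+O(\ell a^4),\qquad\dot D=V_2-V_1+O(\ell a^4),\notag\\
\dot h_i=-\partial_1(\psi_{c_j}+\delta g)(c_i)+O(\ell a^4),\label{ode}
\end{gather}
and
\begin{align}\label{vPsi}
v=J\nabla\Psi+O(\ell a^4)\qquad\text{on }\HH\setminus\bigl(B(c_1,\tfrac1{10})\cup B(c_2,\tfrac1{10})\bigr).
\end{align}
On $\B\setminus B(c_1,1/10)$ the difference $\Psi-\Psi_0$ is $o(1)$ in $C^2$, and it vanishes on the axis. So $\phi:=\Psi/x_2$ satisfies $\phi-\phi_0=o(1)$ in $C^1$ there.

Near the axis we use the exact decomposition
\begin{align}\label{split}
v=v^s+\delta J\nabla G\theta+T^{-10}J\nabla G\beta.
\end{align}
The field $v^s$ is harmonic away from the cores, $v^s_1$ is even in $x_2$, and $v^s_2$ is odd. Moreover $v^s-J\nabla\Psi_0=o(1)$ in $C^3([-8,8]\times[-\frac12,\frac12])$. Lemma \ref{strain} then gives
\begin{align}\label{vert}
v_2=x_2\bigl(-\partial_1\phi_0+o(1)\bigr)\qquad\text{for }|x_1|\le8,\quad T^{-5}\le x_2\le\tfrac12.
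\end{align}
Finally, we introduce the \emph{layer}
\begin{align*}
\LL(t)=\{x\in\B:\ |\Psi(t,x)|\le3\ell^2\eta\}.
\end{align*}
It lies within distance $o(1)$ of the union of $\Gamma$ and the axis.

The first lemma says that the plateau is so close to steady that, after multiplication by $\delta$, its fluctuations are negligible compared with $\eta$.

\begin{lem}[The plateau is almost steady]\label{steady}
We have
\begin{align}\label{st}
|\partial_tG\theta|\lesssim\ell^4\eta\quad\text{on }\{x_1\ge-6,\ |x_2|\le6\},\qquad|\partial_1g(c_i)|\lesssim\ell^3\eta.
\end{align}
\end{lem}

\begin{proof}[Proof of Lemma \ref{steady}]
\texttt{Step 1}. The layer. Let $\varepsilon=3\ell^2\eta$, so that $\log(1/\varepsilon)\lesssim\ell$. Near $P$ and $Q$ the pair $(\phi,x_2)$ is a uniformly bi-Lipschitz chart. In this chart $\LL=\{|\phi|x_2\le\varepsilon\}$ and $|\nabla\Psi|\lesssim|\phi|+x_2$. Split dyadically according to the size $r$ of $|\phi|+x_2+\sqrt\varepsilon$. Each of the $O(\ell)$ pieces is covered by $O(1)$ rectangles with sides $r$ and $\varepsilon/r$. The rest of $\LL$ is covered by $O(1)$ bi-Lipschitz images of such rectangles with $r=1$. The integral of $|x-y|^{-1}$ over one rectangle is $O(\ell\varepsilon/r)$. Hence
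\begin{align}\label{layer}
|\LL|\lesssim\ell^3\eta,\qquad\sup_x\int_\LL\frac{|\nabla\Psi(y)|}{|x-y|}\,dy\lesssim\ell^4\eta.
\end{align}

\texttt{Step 2}. The wake. On $\{x_1\le-5\}$ we have $|\nabla\psi_{c_1}|\le1/5$, so $v_1\le-1/2$ and $|v|\le2$ by \eqref{vPsi}. In particular no particle returns from this region. By (B3) the plateau crosses the line $x_1=-5$ at heights $O(\ell^2\eta)$. It follows that
\begin{align}\label{wake}
\int_{y_1\le-5}\frac{\theta(t,y)}{y_1^2}\,dy\lesssim\int_{t_0}^t\frac{\ell^2\eta(s)}{(1+t-s)^2}\,ds\lesssim\ell^2\eta(t).
\end{align}
By \eqref{vert}, the part of $\supp\theta$ with $-7\le y_1\le-5$ still lies at heights $O(\ell^2\eta)$.

\texttt{Step 3}. The time derivative. Let $\Theta=1_\B\,\chi(\Psi/(\ell^2\eta))$. This function is smooth and has compact support in the interior of $\B$. By (B3), $\theta'=\theta-\Theta$ is supported in $\LL\cup\{y_1\le-5\}$. We have
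\begin{align*}
\partial_t\theta=-\nabla\cdot(v\theta')-v\cdot\nabla\Theta.
\end{align*}
By \eqref{vPsi} and \eqref{par}, $|v\cdot\nabla\Theta|\le1_\LL|\nabla\Psi|$, and $|v|\le|\nabla\Psi|+\eta$ on $\LL$. For $x$ as in \eqref{st} with $x_2\ge0$, the bounds \eqref{kernel} give
\begin{align*}
|\partial_tG\theta(x)|\lesssim\int_\LL\frac{|\nabla\Psi|+\eta}{|x-y|}\,dy+\int_{-7\le y_1\le-5}\frac{\theta\,dy}{|x-y|}+\int_{y_1\le-7}\frac{\theta\,dy}{y_1^2}\lesssim\ell^4\eta.
\end{align*}

\texttt{Step 4}. The vertical velocities. For $y\in\B$ we have $|\partial_{x_1}G(c_2,y)|\lesssim D^{-3}$. Together with \eqref{kernel} and \eqref{wake}, this bounds $\partial_1g(c_2)$.

For $c_1$ we use that $\Theta$ is a function of $\Psi$:
\begin{align*}
0=\int\Theta\,\partial_1\Psi=-4\pi\,\partial_1G\Theta(c_1)+\int\Theta\,\partial_1\psi_{c_2}+\delta\int\Theta\,\partial_1g.
\end{align*}
The second term on the right is $O(\eta)$. The operator $\theta\mapsto\partial_1g$ is antisymmetric, and $|\partial_1G\Theta(y)|\lesssim(1+|y|)^{-2}$. So by \eqref{layer} and \eqref{wake},
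\begin{align*}
\Bigl|\int\Theta\,\partial_1g\Bigr|+|\partial_1G\theta'(c_1)|\lesssim\int\frac{|\theta'(y)|}{(1+|y|)^2}\,dy\lesssim\ell^3\eta.
\end{align*}
Since $\partial_1g(c_1)=\partial_1G\Theta(c_1)+\partial_1G\theta'(c_1)$, the lemma follows.
\end{proof}

The function $\partial_tG\theta$ is harmonic on $B(c_i,1/5)$. Hence all its spatial derivatives are $O(\ell^4\eta)$ on $B(c_i,1/10)$.

\begin{lem}[Motion of the centers]\label{centers}
We have
\begin{align}\label{motion}
\dot h_1=-\frac{8+o(1)}{D^3},\qquad\dot h_2=\frac{8+o(1)}{D^3},\qquad\dot Z=\frac{Z^2-16+o(1)}{D^2}.
\end{align}
The inequalities in \textup{(B1)} are strict.
\end{lem}

\begin{proof}[Proof of Lemma \ref{centers}]
From $\psi_{c_j}(x)=\log(1+4x_2h_j|x-c_j|^{-2})$ we see that $\partial_1\psi_{c_2}(c_1)$ and $-\partial_1\psi_{c_1}(c_2)$ both equal $(8+o(1))D^{-3}$. The formulas for $\dot h_i$ now follow from \eqref{ode}, \eqref{st} and \eqref{par}.

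By (B0), $|\dot D|\lesssim1/D$. Hence $\frac d{dt}\partial_2\psi_{c_j}(c_i)=O(D^{-4})$. Since $\nabla^2g(c_1)=O(1)$ and $\nabla^2g(c_2)=O(D^{-2})$, we also have $\frac d{dt}\partial_2g(c_i)=O(\ell^4\eta)$. Therefore $\dot V_2-\dot V_1=-(16+o(1))D^{-3}$, which gives the formula for $\dot Z$.

Finally, $|h_i-1|\lesssim\ell^{-5}$ by \eqref{par}, and $\frac d{dt}D^2=2Z+o(1)\in[3,13]$.
\end{proof}

\begin{lem}[Control of the cores]\label{cores}
If $r_0$ is a sufficiently small constant, then $\E(\rho_i)\lesssim a^4$, and $|x-c_i|\le r_0/2$ on $\supp\rho_i$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{cores}]
We use the coordinate $y=x-c_i(t)$ and write $\rho=\rho_i$. Let $\Pi$ and $\Pi'$ take the first order Taylor polynomial at $0$ in the variables $y$ and $y'$ respectively. The mirror image of the core acts through the kernel $I(y,y')=2\log|y-\bar y'+2h_ie_2|$. Put
\begin{align*}
\Phi(t,y)=(1-\Pi)\bigl[I(y,0)+(\psi_{c_j}+\delta g)(c_i+y)\bigr],\qquad\tilde I=(1-\Pi)(1-\Pi')I.
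\end{align*}
On $B(0,1/10)$ the Laplacian of $\Phi$ is a constant independent of time. By Lemmas \ref{steady} and \ref{centers},
\begin{align*}
|\nabla^2\Phi|\lesssim1,\qquad|\partial_t\nabla^2\Phi|\lesssim\eta,\qquad|\tilde I|+\eta^{-1}|\partial_t\tilde I|\lesssim|y|^2|y'|^2.
\end{align*}
For large $T$ the constants here do not depend on $r_0$.

Since $\int\rho=1$ and $\int y\rho=0$, the density $\rho$ is transported by the field
\begin{align*}
J\nabla\psi+b(t)+w,\qquad\psi=-2\log|\cdot|*\rho+\Phi+\int\tilde I(\cdot,y')\rho(y')\,dy'.
\end{align*}
Here $b$ is constant in space, and $w=w'+w''$ is normalized by $\int\rho w'=\int\rho w''=0$. The field $w'$ is the error made in replacing the other core by a Dirac mass, so $|\nabla w'|\lesssim\ell a^4D^{-3}$. The field $w''=O(T^{-10})$ is due to $\beta$. The center of mass stays at $0$, and this forces $b=-J\int\rho\nabla\psi$.

\texttt{Step 1}. The energy defect. Let
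\begin{align*}
\mathcal H=-\E(\rho)+\int\Phi\,(\rho-\rho_a)+\frac12\iint\tilde I(y,y')\rho(y)\rho(y').
\end{align*}
The variational derivative of $\mathcal H$ with respect to $\rho$ is $\psi$. Neither $J\nabla\psi$ nor $b$ contributes to its time derivative, so
\begin{align*}
\dot{\mathcal H}=\int\partial_t\Phi\,(\rho-\rho_a)+\frac12\iint\partial_t\tilde I\,\rho\rho+\int\rho\,\nabla\psi\cdot w.
\end{align*}
After symmetrizing the singular part, the contribution of $w'$ is $O(\|\nabla w'\|_\infty)=O(\ell a^4\eta)$. That of $w''$ is $O(a^{-1}T^{-10})$. Also $\int|y|^2\rho\lesssim a^2$ by Lemma \ref{core}(1). Integrate in time, using \eqref{par} and Lemma \ref{core}(2). For $\bar\E=\sup_t\E(\rho)$ we obtain
\begin{align*}
\bar\E\le C\bigl(a^4+a^2\bar\E^{1/2}+r_0^2\bar\E\bigr),
\end{align*}
with $C$ independent of $r_0$ once $T$ is large. We fix $r_0$ so that $Cr_0^2\le1/2$ and $|\Phi|\le1/10$ on $B(0,r_0)$. Then $\bar\E\lesssim a^4$.

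\texttt{Step 2}. The support. For $k=0,1,2$ let $R_k=r_0e^{3k-9}$. Let $m_k$ be the supremum in time of the mass of $\rho$ outside $B(0,R_k)$, and put
\begin{align*}
w_k=-2J\nabla\log|\cdot|*(\rho1_{|y|>R_k}).
\end{align*}
By Lemma \ref{core}(1), $m_0\lesssim a^4$. By Lemma \ref{core}(3), a particle of the core with $|y|\ge eR_k$ has velocity
\begin{align*}
J\nabla(-2\log|y|+\Phi)+w_k+O(\eta).
\end{align*}
Let $H=2\log|y|-\Phi-C\int_{t_0}^t\eta$ with $C$ large. Then $|H-2\log|y||\le1/5$, and along such a particle
\begin{align}\label{H}
\dot H\le\nabla H\cdot w_k.
\end{align}

For $k=0,1$ choose a smooth nondecreasing $f$ such that $f(H)=0$ for $|y|\le eR_k$ and $f(H)=1$ for $|y|\ge R_{k+1}$. The kernel defining $w_k$ is odd and $\nabla[f(H)]$ is Lipschitz. So symmetrization gives
\begin{align*}
\frac d{dt}\int\rho f(H)\le\int\rho\,\nabla[f(H)]\cdot w_k\lesssim m_k^2.
\end{align*}
Thus $m_{k+1}\lesssim Tm_k^2$, and $m_2\lesssim T^3a^{16}\le T^{-3}$. Consequently
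\begin{align*}
\|w_2\|_\infty\lesssim(m_2\|\rho\|_\infty)^{1/2}\lesssim\ell^5T^{-9/8}.
\end{align*}
By \eqref{H}, $H$ increases by at most $o(1)$ while a particle stays in $|y|\ge eR_2$. Hence no particle of the core reaches $|y|=e^2R_2<r_0/2$.
\end{proof}

We come to the stripping itself.

\begin{lem}[Erosion]\label{erosion}
The inequalities for $\Psi$ and the upper bound for $x_1$ in \textup{(B3)} are strict. Moreover \eqref{roof} holds for $2t_0\le t\le t_*$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{erosion}]
\texttt{Step 1}. Drift across streamlines. We claim that along a particle in $\LL$,
\begin{align}\label{drift}
|\dot\Psi|\le C\eta,\qquad\dot\Psi\le C\ell^{-6}\eta-c\,\eta\,1_{\{x_2\ge1\}}.
\end{align}
By \eqref{vPsi}, $\dot\Psi=\partial_t\Psi+O(\ell^{-19}\eta)$. On $\B$ the first bracket in \eqref{Psi} is $O(\eta)$, with time derivative $O(\eta D^{-2})$. The last term of \eqref{Psi} is $O(\delta)$, with time derivative $O(\delta\ell^4\eta)$. So, writing $x'=x/h_1$, we have $|\Psi_0(x')|\le\ell^{-12}$ on $\LL$ and
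\begin{align*}
\dot\Psi=-\frac{\dot h_1}{h_1}\Bigl(\Psi_0(x')+x_2'\,x'\cdot\nabla\phi_0(x')\Bigr)+O(\ell^{-10}\eta).
\end{align*}
Either $x_2'\le\ell^{-6}$ or $|\phi_0(x')|\le\ell^{-6}$. In the second case $x'\cdot\nabla\phi_0(x')\le-c$ by Lemma \ref{oval}. Since $-\dot h_1\sim\eta$, this proves \eqref{drift}.

\texttt{Step 2}. Itineraries. Remove from $\LL$ the two boxes $\{|x_1\pm\sqrt3|\le r_1,\ x_2\le r_1\}$ around $P$ and $Q$. Four thin pieces remain. On each of them $v=J\nabla\Psi_0+o(1)$, and $J\nabla\Psi_0$ is bounded away from zero. A particle that stays in $\LL$ crosses each piece in time $O(1)$, in the following direction:
\begin{itemize}
\item along the axis from $x_1=5$ to the box of $Q$, where $\Psi\le0$;
\item along $\Gamma$ from the box of $Q$ to the box of $P$;
\item along the axis from the box of $P$ to the box of $Q$, where $\Psi\ge0$;
\item along the axis from the box of $P$ to $x_1=-5$, where $\Psi\le0$.
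\end{itemize}
Suppose that $x_2\ge T^{-4}$. By \eqref{r1} and \eqref{vert}, $\dot x_2\le-x_2/2$ in the box of $P$ and $\dot x_2\ge x_2/2$ in the box of $Q$. So such a particle stays in a box for a time at most $8\ell$.

Call a time interval of length $\tau=100\ell$ a \emph{window}. On $\LL$, the inequality $|\Psi|\ge T^{-2}$ implies $x_2\ge T^{-4}$. We conclude the following.
\begin{itemize}
\item[(a)] A particle that stays in $\LL\cap\{\Psi\ge T^{-2}\}$ during a window runs along all of the second piece at least once. By \eqref{drift}, its value of $\Psi$ drops by at least $c\eta$ over the window.
\item[(b)] No particle stays in $\LL\cap\{\Psi\le-T^{-2}\}$ during a whole window.
\end{itemize}
Note also that, within one window, $\Psi$ changes by $O(\ell\eta)$ along a particle in $\LL$, while $\ell^2\eta$ changes by $O(\ell^{-7}\eta)$.

\texttt{Step 3}. Strictness in (B3). Suppose that a point of $\NN(t)\cap\B$ has $\Psi=\ell^2\eta(t)$. Follow it backward for a time $\min(\tau,t-t_0)$. It keeps $\Psi=(1+o(1))\ell^2\eta>0$, so it stays in $\LL$. It cannot reach the time $t_0$, because $\Psi\le C\eta$ on $\NN(t_0)\cap\B$. By (a), its value at time $t-\tau$ exceeds $\ell^2\eta(t-\tau)$. This contradicts (B3).

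Suppose next that a point of $\supp\theta(t)\cap\B$ has $\Psi=-\ell^2\eta(t)$. At earlier times this particle had $x_1\ge-5$, so it was in $\B$ by (B3). For a backward time $\min(\tau,t-t_0)$ it keeps $\Psi=-(1+o(1))\ell^2\eta$. This contradicts either (b) or the bound $\Psi\ge-C\eta$ on $\supp\theta(t_0)$.

Finally, a point of $\B$ with $x_1=\sqrt3+r_1/2$ and $\Psi\ge-\ell^2\eta$ has $x_2=o(1)$, and so $v_1<0$. The plateau therefore never reaches this line.

\texttt{Step 4}. Proof of \eqref{roof}. Take a point of the segment in \eqref{roof} at a time $t\ge2t_0$, and follow it backward. At the start $|\Psi|\lesssim T^{-3}$. Within time $O(1)$ the particle is in the box of $P$, with $x_2\sim T^{-3}$. It then rises to height $r_1$ and runs backward along $\Gamma$. All this takes less than one window, and by \eqref{drift} we have $\Psi\ge c\eta$ at the end.

During each further backward window $\Psi$ never loses more than $C\ell^{-5}\eta$, and by (a) it gains at least $c\eta$ in total. After $O(\ell^2)$ windows we reach $\Psi>\ell^2\eta$. The elapsed time is $O(\ell^3)$, which is less than $t_0$. By (B3) the particle does not belong to $\NN$.
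\end{proof}

\begin{proof}[Proof of Proposition \ref{strip}]
By Lemmas \ref{centers}--\ref{erosion} and continuity in time, (B1)--(B3) hold for as long as (B0) does. It remains to choose $\zeta$.

Suppose that for every $\zeta\in[3,5]$ the function $Z$ reaches $5/2$ or $11/2$ before time $T$. By \eqref{motion} the first such crossing is transversal. As $Z$ is continuous in $(t,\zeta)$, the value reached first is locally constant in $\zeta$, hence constant. But $\dot Z<0$ when $Z=7/2$, and $\dot Z>0$ when $Z=9/2$. So this value is $5/2$ for $\zeta=3$ and $11/2$ for $\zeta=5$, a contradiction.
\end{proof}

\section{Creation of large Lagrangian deformation}
We keep the solution given by Proposition \ref{strip}. The axis is invariant under the flow. Let $q(t)<q'(t)$ be the trajectories on the axis with $q(t_0)=\sqrt3$ and $q'(t_0)=\sqrt3+r_1/2$. Since $v_1(x_1,0)=U(x_1)+o(1)$ for $|x_1|\le8$, we have
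\begin{align*}
q(t)=\sqrt3+o(1),\qquad q'(t)\le\sqrt3+r_1/2.
\end{align*}

\begin{prop}[Large deformation]\label{deform}
There is $c>0$ such that, for large $T$,
\begin{align*}
q'(T)-q(T)\le e^{-c\delta T^2},\qquad\|\nabla u(T)\|_\infty\ge c\delta T,\qquad\|\nabla\omega(T)\|_\infty\ge e^{cT}.
\end{align*}
\end{prop}

\begin{proof}[Proof of Proposition \ref{deform}]
We propagate two barriers on $[2t_0,T]$. The first forces the plateau to fill a sector to the left of $q$. The second keeps the plateau almost entirely out of the region to the right of $q$, where it would weaken the strain.

\texttt{Step 1}. The barriers. Let $s=t-2t_0$, and let $0<\kappa_1\le\kappa_2<1$ be small constants to be chosen. Put
\begin{gather*}
z=q(t)-x_1,\qquad p=\frac{x_1+2\sqrt3}6,\qquad F=x_2z^{20}p^{10},\\
\RR(t)=\bigl\{p\ge0,\ 0\le x_2\le\min(z,T^{-3})\bigr\},\qquad m(t)=(r_1e^{-\kappa_1s})^{21}.
\end{gather*}
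For $0<r\le1$ define
\begin{align*}
\mu(r)=1+\delta\min\Bigl(\log\frac1r,\ \kappa_1s\Bigr),\qquad k(r)=\frac{\sqrt\delta\,r}{\mu(r)},\qquad k(0)=0,
\end{align*}
and let
\begin{align*}
r_*(t)=r_1\exp\bigl(-\kappa_2s-\tfrac12\kappa_1\kappa_2\delta s^2\bigr).
\end{align*}
Then $r_*\le r_1e^{-\kappa_1s}$ and $\dot r_*=-\kappa_2\mu(r_*)r_*$. The function $r\mu(r)$ is increasing. The function $k$ is Lipschitz, with $0\le\partial_rk\le1$ and $\partial_tk\ge-\delta k$. We claim that
\begin{align}
F&<m&&\text{on }\NN\cap\RR,\label{bar1}\\
x_1-q&<r_*+k(x_2)&&\text{on }\bigl(\supp\theta\cap\{x_1\ge q\}\bigr)\cup\{(q',0)\}.\label{bar2}
\end{align}
By (B3) and Lemma \ref{oval}, the points in \eqref{bar2} satisfy $x_2=o(1)$ and $x_1-q\le r_1/2+o(1)$. Also $F\lesssim T^{-3}$ on $\RR$. So both claims hold at $s=0$.

In Steps 2--4 we let $t\in(2t_0,T]$ be such that both claims hold on $[2t_0,t)$, and we prove them at time $t$. This suffices, because by compactness the set of times at which one of them fails is closed. By continuity, at time $t$ we already know that \eqref{bar2} holds with $\le$, and that $F\le m$ at the points of $\NN$ interior to $\RR$.

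\texttt{Step 2}. The strain. Write $S(r)=S_\theta(q,r)$. The region $y_1<q$ contributes to $S$ with a nonnegative sign. On the sector
\begin{align*}
z/2<x_2<z,\qquad e^{-\kappa_1s}<z<T^{-3},
\end{align*}
we have $F>m$, and hence $\theta=1$. The contribution of this sector to $S(r)$ is at least $\kappa_0(\min(\log\frac1r,\kappa_1s)-3\ell)$, where $\kappa_0\in(0,1/4]$ is an absolute constant.

By \eqref{bar2}, the part of $\supp\theta$ with $y_1>q$ is contained in the union of $\{0<y_1-q\le2r_*\}$ and $\{0<y_1-q\le2k(y_2)\}$. For $r\ge r_*$ its contribution to $S(r)$ is therefore bounded in absolute value by a constant times
\begin{align*}
1+\int_{r_*/2}^1\frac{\delta}{\mu(y_2)^2}\frac{dy_2}{y_2}\le1+\int_0^\infty\frac{\delta\,d\sigma}{(1+\delta\sigma)^2}+\frac{\delta\log(2/r_*)}{(1+\delta\kappa_1s)^2}\le C(\kappa_1).
\end{align*}
Set $\kappa_2=\kappa_0/4$. Since $\delta\ell=o(1)$, we obtain for $r_*\le r\le1$ that
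\begin{align}\label{S}
\delta S(r)\ge-o(1),\qquad\tfrac12+\delta S(r)\ge4\kappa_2\mu(r).
\end{align}

Below we apply Lemma \ref{strain} to the terms of \eqref{split}, always at radii $r\ge e^{-T^2}$. At such radii the term containing $\beta$ contributes $O(T^{-8}r)$, and we absorb it into the error $O(\delta r)$.

\texttt{Step 3}. Proof of \eqref{bar1}. Suppose that $x\in\NN\cap\RR$ and $F(x)\ge m$. Since $F\le z^{21}$ on $\RR$, we have $z\ge r_*$.

We first check that this particle was in $\RR$ just before time $t$. As $F>0$, only the upper boundary of $\RR$ matters. If $x_2=T^{-3}$, then $x_1>\sqrt3-r_1$ by \eqref{roof}, and $\dot x_2>0$ by \eqref{vert}. If $x_2=z$, then \eqref{r1}, \eqref{s1} and \eqref{S} give $\dot x_2>0>\dot z$. So in all cases the particle was in $\RR$, and it had $F<m$. It follows that $F(x)=m$ and
\begin{align}\label{contra}
\frac d{dt}\log F\ge-21\kappa_1
\end{align}
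along the particle at time $t$. The same reasoning shows that $F\le m$ on all of $\NN\cap\RR$.

Let $r=\frac12\min(z,p,T^{-3})$. The half-disk of radius $r$ about $(x_1,0)$ lies in $\RR$. Since $x$ maximizes $F$ on $\NN\cap\RR$, the points of $\NN$ in this half-disk have $y_2\le2^{30}x_2$. Suppose that $x_2<r$. The kernel of $S_\theta(x_1,\cdot)$ is odd in $y_1-x_1$, so we may replace $\theta$ by $\theta-1$ in the half-annulus with radii $x_2$ and $r$. This gives
\begin{align*}
|S_\theta(x_1,x_2)-S_\theta(x_1,r)|\lesssim\int_{\{|y|>x_2,\ 0<y_2<2^{30}x_2\}}\frac{y_2}{|y|^3}\,dy\lesssim1.
\end{align*}
Combine this with \eqref{s2}, or use \eqref{s2} alone if $x_2\ge r$. In both cases
\begin{align*}
S_\theta(x_1,x_2)=S(z)+O\bigl(1+\log(z/r)\bigr)=S(z)+O(\ell/p).
\end{align*}

Now apply \eqref{s1} with $b=x_1$ and with $b=q$. Since
\begin{align*}
\frac{U(q)-U(x_1)}{q-x_1}=-\frac{x_1+\sqrt3}{1+x_1^2}+o(1),
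\end{align*}
we find
\begin{gather*}
\frac{\dot x_2}{x_2}=-U'(x_1)+\delta S(z)+\frac{o(1)}p,\qquad\frac{\dot p}p=\frac{U(x_1)+o(1)}{x_1+2\sqrt3},\\
\frac{\dot z}z=-\frac{x_1+\sqrt3}{1+x_1^2}-\delta S(z)+o(1).
\end{gather*}
Therefore
\begin{align*}
\frac d{dt}\log F=\frac{8x_1}{(1+x_1^2)^2}-\frac{30(x_1+\sqrt3)^2}{(1+x_1^2)(x_1+2\sqrt3)}-19\,\delta S(z)+\frac{o(1)}p.
\end{align*}
For $0\le x_1\le2$ the first fraction is less than $3$ and the second is greater than $3$. For $x_1\le0$ the first two terms are nonpositive and have no common zero. So their sum is at most $-c/p$, with $c>0$ absolute. By \eqref{S} and $p\le1$, we get $\frac d{dt}\log F\le-c/2$. This contradicts \eqref{contra} if we fix $\kappa_1\le\kappa_2$ with $21\kappa_1<c/2$.

\texttt{Step 4}. Proof of \eqref{bar2}. Suppose that one of the particles in \eqref{bar2} has $w:=x_1-q=r_*+k(x_2)$. Let $r=|(w,x_2)|\ge r_*$. By \eqref{r1} and the parity of $v^s$,
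\begin{align*}
v_1^s(x)\le v_1^s(x_1,0)\le v_1^s(q,0)-w/2,\qquad v_2^s(x)\ge x_2/2.
\end{align*}
Hence \eqref{s1} and \eqref{S} give
\begin{align}\label{wdot}
\dot w\le-4\kappa_2\mu(r)w+C\delta r,\qquad\dot x_2\ge-C\delta r.
\end{align}

If $x_2\ge w$, then $x_2\le\delta^{-1/2}\mu(x_2)w\le\delta^{-1/2}\mu(w)w$. So in every case $r\le2\delta^{-1/2}\mu(w)w\le T^2w$. It follows that $\delta r=o(1)\mu(w)w$ and $\mu(r)\ge\mu(w)-o(1)$. In the sense of one-sided derivatives,
\begin{align*}
\frac d{dt}\bigl(w-r_*-k(x_2)\bigr)\le-3\kappa_2\mu(w)w+\kappa_2\mu(r_*)r_*<0.
\end{align*}
Then \eqref{bar2} failed shortly before $t$, a contradiction.

\texttt{Step 5}. Conclusion. Both barriers hold up to time $T$. The second gives $q'(T)-q(T)\le r_*(T)\le e^{-c\delta T^2}$. The computation \eqref{wdot} at the point $(q+r_*,0)$ gives
\begin{align*}
\|\nabla u(T)\|_\infty\ge3\kappa_2\mu(r_*)\ge c\delta T.
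\end{align*}
By the first barrier, $\theta=1$ at a point $(0,x_2)$ with $x_2\lesssim m(T)$. There $\omega\ge\delta/2$, while $\omega=0$ on the axis. Hence $\|\nabla\omega(T)\|_\infty\ge e^{cT}$.
\end{proof}

\section{Norm inflation from the deformation}
For smooth data the inflation is carried by the term $T^{-10}\beta_0$ in \eqref{data}, which has been arbitrary so far.

\begin{proof}[Proof of Theorem \ref{thm3}]
Choose $\beta_0$ equal to $x_2f_0(x_1)$ near the axis, where $f_0\in C_c^\infty(\R)$ satisfies
\begin{align*}
f_0(\sqrt3)=0,\qquad f_0'(\sqrt3)=1,\qquad f_0(\sqrt3+r_1/2)=f_0'(\sqrt3+r_1/2)=0.
\end{align*}
The other terms of \eqref{data} vanish near the axis. Let $f(t,x_1)=\partial_2\omega(t,x_1,0)$. Differentiating the vorticity equation and restricting to the axis gives
\begin{align*}
(\partial_t+v_1\partial_1)f=f\,\partial_1v_1,\qquad(\partial_t+v_1\partial_1)\partial_1f=f\,\partial_1^2v_1.
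\end{align*}
Thus $f$ vanishes along $q$ and $q'$, and $\partial_1f$ is constant along both trajectories. Its values there are $T^{-10}$ and $0$. By Proposition \ref{deform},
\begin{align*}
\|\nabla^3\omega(T)\|_\infty\ge T^{-10}e^{c\delta T^2}.
\end{align*}
The flow from time $t_0$ to time $T$ preserves area, and it shrinks a segment of length $r_1/2$ to length at most $e^{-c\delta T^2}$. So its differential has norm $\gtrsim e^{c\delta T^2}$ at some point.

We return to the fixed frame and rescale. With $A=a^2/\ell$, let
\begin{align*}
\tilde\omega(t,x)=A\,\omega(t_0+At,ax).
\end{align*}
This is again a solution of \eqref{euler}. At time $0$ its cores are translates of $\pm4\pi\ell^{-1}\rho_*$. The remaining terms are supported on a set of area $O(a^{-2})$, and their derivatives of order $j$ are $O(A(a\ell^{15})^j)$. Hence every $W^{j,1}$ and $W^{j,\infty}$ norm of $\tilde\omega(0)$ is $O(\ell^{-1})$. Also $\|u(t_0)\|_2^2=2\int_\HH\omega\,G\omega\lesssim\ell$, so
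\begin{align*}
\|\tilde u(0)\|_2=Aa^{-2}\|u(t_0)\|_2\lesssim\ell^{-1/2}.
\end{align*}
The datum is therefore as small as required when $T$ is large.

The time $T$ corresponds to $t=(T-t_0)/A\sim\ell^{11}T^{7/4}$. The rescaling leaves the norm of the differential of the flow unchanged. It multiplies $\nabla u$ by $A$ and $\nabla^j\omega$ by $Aa^j$. Since
\begin{align*}
\delta T^2=t^{8/7-o(1)},\qquad A\delta T=t^{1/7-o(1)},\qquad T=t^{4/7-o(1)},
\end{align*}
all four inequalities in \eqref{four} hold for large $T$.
\end{proof}

In the class $\mathcal Y$ we may perturb at an arbitrarily small scale and break the symmetry. The next lemma is the $C^1$ counterpart of the perturbation step of \cite{BL}.

\begin{lem}[Large deformation induces $C^1$ inflation]\label{inflate}
Let $\omega_0\in C_c^\infty(\R^2)$, and suppose that $\|DX(t)\|_\infty>M$ in the operator norm. For every $\epsilon>0$ there is $\tilde\omega_0\in C_c^\infty(\R^2)$ such that
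\begin{align*}
\|\tilde\omega_0-\omega_0\|_{\mathcal Y}\le C\epsilon,\qquad\|\nabla\tilde\omega(t)\|_\infty>\epsilon M,
\end{align*}
where $C$ is an absolute constant.
\end{lem}

\begin{proof}[Proof of Lemma \ref{inflate}]
Since $\det DX=1$, there are a point $x_0$ and a unit vector $e$ with $|DX(t,x_0)e|<1/M$. Fix $b\in C_c^\infty(B(0,1))$ with $b(0)=1$. For small $h>0$ put
\begin{align*}
\tilde\omega_0=\omega_0\pm\epsilon h\,b\Bigl(\frac{\cdot-x_0}h\Bigr),
\end{align*}
with the sign chosen so that $|\tilde\omega_0(x_0)-\tilde\omega_0(x_0+he)|\ge\epsilon h$. We have
\begin{align*}
(\partial_t+\tilde u\cdot\nabla)(\tilde\omega-\omega)=-(\tilde u-u)\cdot\nabla\omega,\qquad\|\tilde u-u\|_\infty\lesssim\|\tilde\omega-\omega\|_{L^1\cap L^4}.
\end{align*}
By Gronwall's inequality, $\|\tilde u-u\|_\infty=O(h^{3/2})$ on $[0,t]$, with a constant independent of $h$. As $u$ is Lipschitz, the two flows differ by $O(h^{3/2})$. Hence $|\tilde X(t,x_0+he)-\tilde X(t,x_0)|<h/M$ for small $h$. The values of $\tilde\omega(t)$ at these two points differ by at least $\epsilon h$.
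\end{proof}

\section{From local to generic growth: gluing}
It remains to see that the local solution is not disturbed by distant vorticity.

\begin{lem}[Distant patches]\label{glue}
Let $\omega_0,\omega_0'\in C_c^\infty(\R^2)$, and suppose that the solution with datum $\omega_0'$ satisfies \eqref{four} at time $t$. Then for all large $R$ so does the solution with datum $\omega_0+\omega_0'(\cdot-Re_1)$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{glue}]
After a translation the datum is $\omega_0(\cdot+Re_1)+\omega_0'$. Its norms in $L^1\cap H^k$ are bounded independently of $R$. So on $[0,t]$ the velocity and all its derivatives are bounded independently of $R$.

The vorticity coming from $\omega_0$ stays at distance at least $R-C$ from the origin, and its velocity tends to zero locally uniformly with all derivatives. The vorticity coming from $\omega_0'$ stays in a fixed ball. By the Arzel\`a--Ascoli theorem and uniqueness, the vorticity, the velocity and the flow converge to those generated by $\omega_0'$, locally uniformly with all spatial derivatives. The strict inequalities \eqref{four} therefore hold for large $R$.
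\end{proof}

The two main theorems now follow.

\begin{proof}[Proof of Theorem \ref{thm1}]
For $1<\gamma<8/7$ and $n\in\mathbb N$, let $\mathcal U_{\gamma,n}$ be the set of $u_0\in\mathcal X$ for which the three inequalities of the theorem hold at some common time $t>n$. This set is open, by continuity of the solution map. Compactly supported divergence-free fields are dense in $\mathcal X$. By Theorem \ref{thm3} and Lemma \ref{glue}, each of them can be moved into $\mathcal U_{\gamma,n}$ by a perturbation that is arbitrarily small in any given $H^k$. So $\mathcal U_{\gamma,n}$ is dense. By Baire's theorem, the intersection over all $n$ and all rational $\gamma\in(1,8/7)$ is a dense $G_\delta$ set, and it has the required property.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $\mathcal V_{\gamma,n}$ be the set of $\omega_0\in\mathcal Y$ such that $\|\nabla\omega(t)\|_\infty>\exp(t^\gamma)$ for some $t>n$. It is open, because the Lipschitz norm is lower semicontinuous under weak convergence.

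To prove density, take $\omega_0\in C_c^\infty(\R^2)$, $\epsilon>0$ and $\gamma'\in(\gamma,8/7)$. Theorem \ref{thm3} and Lemma \ref{glue} give a datum in $C_c^\infty(\R^2)$, within $\epsilon$ of $\omega_0$, for which $\|DX(t)\|_\infty>\exp(t^{\gamma'})$. The time $t>n$ can be taken so large that $\epsilon\exp(t^{\gamma'})>\exp(t^\gamma)$. Lemma \ref{inflate} then gives an element of $\mathcal V_{\gamma,n}$ within $C\epsilon$ of $\omega_0$. We conclude by Baire's theorem as before.
\end{proof}

\end{document}
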